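\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Stackings and the coherence of one-relator products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be any torsion-free coherent group and let $F$ be a finitely generated free group. We prove that $(A*F)/\ncl{w^m}$ is coherent for all $m\geq1$ whenever the image of $w$ in $F$ is neither trivial nor a proper power. We also prove that one-relator products of coherent left-orderable groups are coherent. Both results were previously known for locally indicable factors. The proof rests on a $W$-cycles inequality with linear coefficients, and uses neither division rings nor hierarchies.
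\end{abstract}

\section{Introduction}

A group is \emph{coherent} if its finitely generated subgroups are finitely presented. Baumslag asked whether one-relator groups are coherent \cite{Bau}, and Wise proposed to approach the question by counting the lifts of the relator to a subgroup. The required count, the $W$-cycles inequality, was established by Helfer and Wise \cite{HW} and by Louder and Wilton \cite{LW17}, who introduced stackings for the purpose. It led to coherence for one-relator groups with torsion \cite{LW20,Wise}. Jaikin-Zapirain and Linton then answered Baumslag's question by other means \cite{JL}.

Much of one-relator theory survives when the relator is allowed coefficients from other groups, and this suggests a broader problem.

\begin{question}\label{question}
Let $G$ be a free product of torsion-free coherent groups, and suppose that $r\in G$ is not conjugate into a factor. Is $G/\ncl{r}$ coherent?
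\end{question}

For locally indicable factors the answer is yes. Howie and Short proved this when $r$ is a proper power \cite{HS}, and Jaikin-Zapirain, Linton and S\'anchez-Peralta proved it in general \cite{JLS}. Local indicability supplies a Magnus hierarchy and a division ring containing the group algebra. Neither is available for general torsion-free factors.

There are two main settings beyond local indicability in which the factors are known to embed in the quotient. Chen and Lodha treated left-orderable factors \cite{CL}. Klyachko treated arbitrary torsion-free groups $A$, with a relator in $A*\langle t\rangle$ of exponent sum one \cite{K93}, and later with a relator in $A*F$ whose image in the free group $F$ is not a proper power \cite{K06}. For asphericity in these settings see \cite{GMW} and \cite{FR}. In this paper we answer Question \ref{question} in both settings.

\begin{definition}\label{def:admissible}
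Let $G$ be the free product of finitely many torsion-free groups, called the \emph{factors}, and a finitely generated free group. An element $w\in G$ is \emph{admissible} if it is not a proper power, is not conjugate into a factor, and one of the following holds.
\begin{enumerate}
\item[(a)] $G=A*B$, and the two factors $A$ and $B$ are left-orderable.
\item[(b)] Some homomorphism from $G$ to a free group sends $w$ to an element that is neither trivial nor a proper power.
\end{enumerate}
\end{definition}

Our main theorem provides a compact core for every finitely generated subgroup. It assumes nothing about coherence of the factors.

\begin{theorem}\label{main}
Let $w\in G$ be admissible, let $m\geq1$ and let $H=G/\ncl{w^m}$. The factors embed in $H$. Every finitely generated subgroup $Q\leq H$ acts cocompactly on a contractible $2$-complex $Y$, freely on edges, so that each vertex stabilizer is trivial or conjugate into a factor and each $2$-cell stabilizer is cyclic of order dividing $m$.
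\end{theorem}

\begin{corollary}\label{coherent}
If $w$ is admissible and the factors are coherent, then $G/\ncl{w^m}$ is coherent for every $m\geq1$.
\end{corollary}

\begin{proof}
Let $Q$ and $Y$ be as in Theorem \ref{main}, and let $Q_1,\dots,Q_k$ be the stabilizers of representatives of the vertex orbits. By Bass--Serre theory, $Q$ is the quotient of $Q_1*\dots*Q_k*F'$ by finitely many relators, where $F'$ is free of finite rank. It is enough to show that each $Q_i$ is finitely generated, because it is then finitely presented.

Choose finitely generated subgroups $Q_i^0\leq Q_i$ containing all the letters that occur in the relators and in words for a finite generating set of $Q$. Let $Q^0$ be the quotient of $Q_1^0*\dots*Q_k^0*F'$ by the same relators. Each $Q_i^0$ embeds in $Q$, hence in $Q^0$. So $Q$ is obtained from $Q^0$ by amalgamating the groups $Q_i$ along the $Q_i^0$. Since $Q^0\to Q$ is onto, $Q_i=Q_i^0$.
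\end{proof}

For instance, adding one generator and one relator of exponent sum one to a torsion-free coherent group always gives a coherent group. When there are no factors, the corollary gives a proof by stackings that one-relator groups are coherent. We do not settle Question \ref{question} for all relators. In that generality, even the embedding of the factors is Levin's conjecture, which remains open.

Along the way we extend the $W$-cycles inequality itself. Let $T$ be the Bass--Serre tree of $G$, and call the translates of the axis of $w$ \emph{lines}.

\begin{theorem}\label{wcycles}
Let $G$ be countable and let $w$ be admissible. Suppose that $S\leq G$ acts cocompactly on a subtree $T'\subseteq T$ that is not a point. Let $\mathcal L$ be the set of lines contained in $T'$. If every edge of $T'$ lies on at least two lines of $\mathcal L$, then
\[
\sum_{\ell\in\mathcal L/S}[G_\ell:S_\ell]\leq e-v,
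\]
where $e$ is the number of edge orbits of $T'$ and $v$ is the number of orbits of vertices with trivial stabilizer.
\end{theorem}

The key step is to prove this inequality with vector spaces in place of sets of cells (Lemma \ref{lem:count}). It can then be applied to the kernel of a map between complexes, which shows that Euler characteristic behaves well under folding. This takes over the role of the division ring.

Several ingredients have antecedents. The count in Lemma \ref{lem:count} is a linear form of the arguments of Duncan and Howie \cite{DH} and of \cite{LW17}. Stackings are used in related ways in the dependence theorem of \cite{LW22}, and for polymatroids by Shomroni \cite{Sh}. Orders have been used to bound von Neumann dimension by Linnell \cite{Lin} and Mineyev \cite{Min}. As in \cite{JL}, we prove a homological statement first and then improve it. The clocks in Section \ref{sec:spiral} are relatives of Klyachko's cars \cite{K93}.

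\section{Stackings}

From now on all groups are countable. This costs nothing in Theorem \ref{main}. Indeed, $w$ and the generators of $Q$ involve only countable subgroups of the factors, and $H$ is recovered from the corresponding countable group by amalgamating the factors along those subgroups.

\subsection{Ordering the lines in a tree}

The group $G$ acts on $T$ freely on edges, without inversions, and with torsion-free vertex stabilizers. Let $w\in G$ be neither a proper power nor conjugate into a factor. Its axis has stabilizer $\langle w\rangle$, so the lines carry $G$-invariant orientations. Only finitely many lines pass through each edge. A \emph{random order} on a countable set is a Borel probability measure on the space of its total orders.

\begin{definition}
A \emph{stacking} of $w$ is a $G$-invariant choice, for every two distinct lines that share an edge, of which is higher, subject to the following condition. For each vertex $v$ there is a $G_v$-invariant random order on the lines through $v$ that almost surely agrees with these choices.
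\end{definition}

A stacking in the sense of \cite{LW17} gives one in this sense, with no randomness. Until Section \ref{sec:spiral} we assume that $w$ has a stacking.

The lines through an edge are totally ordered, so there is a highest and a lowest. Translating, we find an edge on which the axis of $w$ is the highest line, and an edge on which it is the lowest. The translates of the first cut every line into \emph{periods}. Each period begins with an edge on which its line is highest, and contains an edge on which its line is lowest.

Fix $m\geq 1$ and write $N=\ncl{w^m}$ and $H=G/N$. The following argument with oriented pictures is the one used in \cite{CL,GMW}, and goes back to \cite{DH}.

\begin{lemma}\label{lem:frei}
The group $N$ acts freely on $T$. Equivalently, the factors embed in $H$.
\end{lemma}

\begin{proof}
Otherwise there is a picture on a disc, with no arcs meeting the boundary, whose boundary label is a non-trivial element of a factor and whose vertices are labelled $w^{\pm m}$. Choose one with the fewest vertices, and consider an innermost component of the graph formed by its vertices and arcs. This is a connected planar graph, with $V$ vertices, $E$ arcs and $F$ faces, say. All faces but one have trivial label.

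An arc determines, up to the action of $G$, an edge of $T$ and two lines through it, read from the vertices at its two ends. If the lines were equal then the two vertices would cancel. We may therefore direct the arc from the lower line to the higher. Every vertex has both an incoming and an outgoing arc. Going round a face with trivial label gives a closed sequence of lines through a single vertex of $T$, so the boundary of such a face is not a directed cycle.

At each of the $2E$ corners, the direction of the arcs switches either as seen from the vertex or as seen from the face, but not both. Hence $2E\geq2V+2(F-1)$, which contradicts Euler's formula.
\end{proof}

\subsection{Estimating the characteristic of a system}

Let $N_0$ be either $1$ or $N$, let $\Gamma=N_0\backslash T$, and let $Q$ be a subgroup of $G/N_0$. Each $N_0$-orbit of lines gives an oriented line or circle immersed in $\Gamma$, which we call a \emph{curve}. The edges of a curve are its \emph{sides}, and its vertices are its \emph{corners}. By Lemma \ref{lem:frei}, the sides over an edge of $\Gamma$ correspond to the lines through a lift of that edge, and likewise for the corners over a vertex. So the stacking descends to $\Gamma$. The group $Q$ acts freely on edges, sides, corners and periods.

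For a finitely generated $\CC Q$-module $M$, let $d(M)$ be the von Neumann dimension of the Hilbert module $\mathrm{Hom}_{\CC Q}(M,\ell^2Q)$. We use the following standard facts \cite[Chapter 1]{Lu}.
\begin{enumerate}
\item[(D1)] The function $d$ is additive on direct sums. If $S\leq Q$ is finite, a module induced from an $n$-dimensional representation of $S$ has dimension $n/|S|$. If $S$ is infinite, $d(\CC[Q/S])=0$.
\item[(D2)] If $M'\to M\to M''\to0$ is exact then $d(M'')\leq d(M)\leq d(M')+d(M'')$.
\item[(D3)] If $M\to M''$ is onto and $d(M)=d(M'')$, then every homomorphism $M\to\ell^2Q$ factors through $M''$.
\end{enumerate}

\begin{lemma}\label{lem:triangular}
Let $I$ be a free $Q$-set with finitely many orbits and a $Q$-invariant partition into blocks. Suppose that the blocks are ordered at random, with $Q$-invariant joint law. Let $J\subseteq I$ be invariant, and let $(r_j)_{j\in J}$ be an equivariant family in $\CC[I]$. Suppose that, almost surely, each $r_j-j$ is a combination of elements above $j$ in its block. Then
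\[
d\bigl(\CC[I]/\langle r_j:j\in J\rangle\bigr)\leq|I/Q|-|J/Q|.
\]
\end{lemma}

\begin{proof}
Let $p$ be the orthogonal projection of $\ell^2I$ onto the closed span of the $r_j$. We must show that $\sum_{i\in I/Q}\|pi\|^2\geq|J/Q|$.

Subtract from $r_j$ its projection to the closed span of those $r_k$ with $k$ above $j$ in the same block. The result has coefficient $1$ at $j$, so we may normalize it to a unit vector $u_j$. The $u_j$ form a random orthonormal family in the range of $p$, with invariant law. By Bessel's inequality and invariance,
\[
\sum_{i\in I/Q}\|pi\|^2\geq\sum_{i\in I/Q}\sum_{j\in J}\mathbb E|u_j(i)|^2=\sum_{j\in J/Q}\sum_{i\in I}\mathbb E|u_j(i)|^2=|J/Q|.\qedhere
\]
\end{proof}

\begin{definition}
A \emph{system} $\EE$ is a $Q$-equivariant family of complex vector spaces $E_v$, $E_e$ and $E_c$, indexed by the vertices, edges and curves of $\Gamma$. It comes with an equivariant family of linear maps: a map $s\colon E_c\to E_e$ for each side $s$ of $c$ over $e$, and a map $E_e\to E_v$ for each end of $e$. We require that:
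\begin{enumerate}
\item[(i)] at each corner, the two composite maps $E_c\to E_v$ agree;
\item[(ii)] each map $s\colon E_c\to E_e$ is injective;
\item[(iii)] $C_0=\bigoplus E_v$ and $C_1=\bigoplus E_e$ are finitely generated $\CC Q$-modules.
\end{enumerate}
The system is \emph{irreducible} if every $E_e$ and $E_v$ is spanned by images of the $E_c$, and the image of each side lies in the sum of the images of the other sides over the same edge. Its \emph{degree} $\deg\EE$ is the sum, over the $Q$-orbits of periods, of $\dim E_c$ for the curve $c$ containing the period.
\end{definition}

Since $Q$ acts freely on edges, the spaces $E_e$ are finite-dimensional and vanish outside finitely many orbits. By (ii), the degree is finite.

\begin{lemma}\label{lem:count}
If $\EE$ is irreducible then $\deg\EE\leq d(C_1)-d(C_0)$.
\end{lemma}

\begin{proof}
Let $s$ be a side of $c$ over $e$. Let $U_s\subseteq E_c$ consist of the vectors $u$ such that $s(u)$ lies in the sum of the images of the higher sides over $e$, and let $n(s)$ be the codimension of $U_s$. The sum of $n(s)$ over the sides over $e$ is $\dim E_e$. Therefore
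\[
d(C_1)=\sum_{s\bmod Q}n(s).
\]
If $s$ is the highest side over $e$ then $n(s)=\dim E_c$, by (ii). If $s$ is the lowest then $n(s)=0$, by irreducibility.

Write $s^+$ for the side following $s$, and $\kappa(s)$ for the corner between them. Let $P$ be the direct sum of one copy of $E_c$ for each corner of each curve $c$. This is a finitely generated free module, and it maps onto $C_0$.

Suppose that $u\in U_s$. Push the relation that witnesses this into the vertex under $\kappa(s)$. We obtain an element of $\ker(P\to C_0)$ which consists of $u$ at the corner $\kappa(s)$, together with terms at corners over the same vertex that are almost surely higher. The same holds for $u\in U_{s^+}$.

At each corner, choose equivariantly whichever of $U_s$ and $U_{s^+}$ has larger dimension, and extend a basis of it to a basis of $E_c$. Order the corners over different vertices independently, and order the basis at each corner in a fixed equivariant way. Lemma \ref{lem:triangular} gives
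\[
d(C_0)\leq\sum_{s\bmod Q}\min\{n(s),n(s^+)\}.
\]
Hence
\[
d(C_1)-d(C_0)\geq\sum_{s\bmod Q}\max\{n(s)-n(s^+),0\}.
\]
Within each period of $c$ the function $n$ falls from $\dim E_c$ to $0$, so the right-hand side is at least $\deg\EE$.
\end{proof}

\subsection{Estimating the characteristic of a complex}

Now take $N_0=N$, and attach a $2$-cell to $\Gamma$ along each curve. The result is a simply connected $H$-complex $X$, whose $2$-cell stabilizers are cyclic of order dividing $m$. Setting $C_2=\bigoplus E_c$, a system defines a chain complex $C_2\to C_1\to C_0$. Put
\[
\chi(\EE)=d(C_0)-d(C_1)+d(C_2).
\]
Since $d(C_2)\leq\deg\EE$, irreducible systems have $\chi\leq0$. Homology has complex coefficients throughout.

\begin{lemma}\label{lem:euler}
Every system satisfies $\chi(\EE)\leq d(H_0(\EE))$. If equality holds, then any homomorphism $C_1\to\ell^2Q$ that vanishes on the image of every side also vanishes on every $1$-cycle.
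\end{lemma}

\begin{proof}
Set $E_c^0=E_c$. Given the spaces $E_c^k$, let $O_s^k$ be the sum of their images under the sides other than $s$ that lie over the same edge as $s$. Define
\[
E_c^{k+1}=\{u\in E_c^k: s(u)\in O_s^k\text{ for every side }s\text{ of }c\}.
\]
Let $\EE^k$ be the subsystem spanned by the $E_c^k$, with chain modules $C_i^k$. The sequence stabilizes at an irreducible subsystem $\EE'$, with chain modules $C_i'$.

We claim that $\partial\colon C_2^k/C_2^{k+1}\to C_1^k/C_1^{k+1}$ is split injective. Follow it by the natural map to $\bigoplus_sE_{e(s)}^k/O_s^k$, where $s$ runs over all sides and $e(s)$ is the edge under $s$. This map is well defined, because $E_{e(s)}^{k+1}\subseteq O_s^k$. The composite is the direct sum, over the curves $c$, of the injections
\[
E_c^k/E_c^{k+1}\longrightarrow\bigoplus_{s\text{ a side of }c}E_{e(s)}^k/O_s^k .
\]
These split equivariantly by Maschke's theorem, which proves the claim.

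Let $R=C_1/(C_1'+\partial C_2)$. Filtering $R$ by the images of the $C_1^k$, the claim and (D2) give
\[
d(R)\leq d(C_1)-d(C_1')-d(C_2)+d(C_2').
\]
The boundary map sends $R$ onto $B=(\partial C_1+C_0')/C_0'$, and
\[
d(C_0)\leq d(C_0')+d(B)+d(H_0(\EE)).
\]
Combining these,
\[
\chi(\EE)\leq\chi(\EE')+\bigl(d(B)-d(R)\bigr)+d(H_0(\EE)).
\]
The first two terms are non-positive, which proves the inequality. If equality holds then $d(B)=d(R)$. A homomorphism as in the statement factors through $R$, hence through $B$ by (D3), and so it kills all $1$-cycles.
\end{proof}

A combinatorial map $f\colon Y\to X$ is a \emph{near-immersion} if distinct sides of $2$-cells over an edge of $Y$ always map to distinct sides in $X$. If $f$ is $Q$-equivariant and $Y$ is cocompact, then the spaces spanned by the fibres of $f$ form a system. Its chain complex is that of $Y$, and its characteristic is
\[
\chi(Y)=\sum_{\sigma\in Y/Q}\frac{(-1)^{\dim\sigma}}{|Q_\sigma|},
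\]
where $1/\infty=0$. Vertex stabilizers are torsion-free, so $\chi(Y)\in\frac1m\ZZ$. If $Y$ is connected then $\chi(Y)\leq1$, by Lemma \ref{lem:euler}.

Any combinatorial map $Y\to X$ can be \emph{folded} to a near-immersion. Whenever two $2$-cells with the same image have corresponding sides over the same edge, identify them together with their boundaries, and repeat. The result is the largest quotient of $Y$ that near-immerses in $X$. Folding therefore preserves equivariance. It is also surjective on fundamental groups.

If $\gamma$ is a loop in $Y$, choose a van Kampen diagram $\Delta\to X$ for its image. To \emph{cap} $\gamma$ is to glue $Q\times\Delta$ to $Y$ along the translates of $\gamma$ and then fold. Capping is surjective on fundamental groups and kills the translates of $\gamma$.

\begin{lemma}\label{lem:collapse}
Every finite complex that near-immerses in $X$ collapses to a graph. Consequently, if $Y\to X$ is any near-immersion, then $H_2(Y)=0$ and each component of $Y$ has locally free fundamental group.
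\end{lemma}

\begin{proof}
An edge is \emph{free} if exactly one side lies over it. A free edge in the image of a near-immersion lifts to a free edge. So it is enough to rule out a finite connected subcomplex $W\subseteq X$ that has a $2$-cell but no free edge.

Take $Q=1$, and cap finitely many loops of $W$ to obtain a finite simply connected near-immersion $Y\to X$. The complex $W$ embeds in $X$, hence in $Y$. Collapse $Y$ along free edges for as long as possible, and let $Y_0$ be the union of the closed $2$-cells that remain. The $2$-cells of $W$ all survive, so $Y_0$ is non-empty. The fundamental group of each component of $Y_0$ is a free factor of $\pi_1Y=1$, so $\chi(Y_0)\geq1$. But the system of $Y_0$ is irreducible, a contradiction.
\end{proof}

This collapsing property is the characterization of diagrammatic reducibility given by Corson and Trace \cite{CT}.

\section{A folding argument}

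Fix a finitely generated subgroup $Q\leq H$. A \emph{model} is a connected cocompact $Q$-complex $Y$ with an equivariant near-immersion $f\colon Y\to X$. Models exist, because $Q$ preserves a connected cocompact subgraph of $X$. Capping a loop in a model gives a model. Our goal is a contractible model.

Consider a surjective equivariant map $Y\to Y'$ of cocompact near-immersions, commuting with the maps to $X$. Write $\KK$ for the kernel of the induced map of systems, and $K_i$ for its chain modules. In every case below, the identifications of vertices follow from those of edges together with finitely many further orbits of pairs. So $K_0$ is finitely generated and $\KK$ is a system. There is an exact sequence
\begin{equation}\label{eq:les}
H_1(Y)\to H_1(Y')\to H_0(\KK)\to H_0(Y)\to H_0(Y')\to0 .
\end{equation}

\subsection{Killing the homology}

\begin{lemma}\label{lem:acyclic}
There is a model with $H_1=0$.
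\end{lemma}

\begin{proof}
The characteristic of a model lies in $\frac1m\ZZ$ and is at most $1$, so we may choose a model $Y$ for which it is maximal. We claim that, for every loop $\gamma$ in $Y$, the cycle $f(\gamma)$ bounds a $2$-chain in $f(Y)$.

Cap $\gamma$ with a diagram $\Delta$ to obtain a model $Y'$. Let $P_1,\dots,P_k$ be the $2$-cells of $\Delta$, regarded as disjoint closed polygons and oriented by their images in $X$. Put
\[
Y^+=Y\sqcup\bigl(Q\times(P_1\sqcup\dots\sqcup P_k)\bigr).
\]
Let $\KK$ be the kernel of the surjection $Y^+\to Y'$. Since $H_1(Y)\to H_1(Y')$ is onto, \eqref{eq:les} shows that $H_0(\KK)\cong(\CC Q)^k$. On the other hand, by (D1), (D2) and the choice of $Y$,
\[
\chi(\KK)\geq\chi(Y^+)-\chi(Y')=\chi(Y)+k-\chi(Y')\geq k.
\]
So equality holds in Lemma \ref{lem:euler}.

Call a polygon of $Y^+$ \emph{outer} if it maps to a $2$-cell outside $f(Y)$. Define a homomorphism $\psi$ from $C_1(Y^+)$ to the free $\CC Q$-module spanned by the sides of $X$, as follows. An edge of an outer polygon, oriented along the polygon, goes to the side of $X$ that it represents. Every other edge goes to $0$.

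Then $\psi$ vanishes on the image of every side of $\KK$. This is clear over a $2$-cell of $f(Y)$. Over any other $2$-cell, a vector of $\KK$ is a combination of outer polygons whose coefficients sum to zero.

For suitable signs $\varepsilon_i$, the cycle $z=\gamma-\sum\varepsilon_i\partial P_i$ lies in $K_1$. Applying Lemma \ref{lem:euler} to each coordinate of $\psi$ gives $\psi(z)=0$. This says that the outer polygons cancel in the image of $\sum\varepsilon_iP_i$ in $C_2(X)$. That image has boundary $f(\gamma)$, so the claim is proved.

Form a model $Z$ from $Y$ by identifying all edges and all $2$-cells that have the same image in $X$, identifying vertices only as this requires. The edges and $2$-cells of $Z$ inject into $X$, so the claim shows that $H_1(Y)\to H_1(Z)$ is zero. By \eqref{eq:les}, $H_1(Z)$ is isomorphic to $H_0$ of the kernel of $Y\to Z$, which is finitely generated. Capping finitely many loops of $Z$ now gives the required model.
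\end{proof}

\subsection{Killing the fundamental group}

The condition $H_1=0$ need not survive the quotients that we are about to take, so we relax it.

An element $x$ of a $\CC Q$-module is \emph{recurrent} if some finite-dimensional subspace contains $gx$ for infinitely many $g\in Q$. A module is \emph{thin} if each of its non-zero quotients contains a non-zero recurrent element. Quotients and extensions of thin modules are thin, and so is any module generated by recurrent elements. By Lemma \ref{lem:acyclic} there are models with thin $H_1$. For the rest of this section, $Y$ is such a model with the fewest orbits of edges.

A \emph{pair} will mean an ordered pair of distinct edges of $Y$ with the same image in $X$. The group $Q$ acts freely on pairs, with finitely many orbits. Suppose that we identify some set of pairs, not necessarily invariant, and then fold. Let $K_*$ be the kernel of the resulting chain map. Each pair $p$ that ends up identified has a class $[p]\in H_0(K_*)$, namely the difference of its initial vertices, or equally of its terminal vertices.

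The classes of the pairs that we began with span $H_0(K_*)$. Indeed, classes add under transitivity, and when two $2$-cells are folded together, all the pairs along their boundaries have the same class as the pair that caused the fold.

\begin{lemma}\label{lem:finite}
If finitely many pairs in $Y$ are identified and the result is folded, then only finitely many cells of $Y$ become identified with others.
\end{lemma}

\begin{proof}
Let $K_*$ be the kernel, so that $H_0(K_*)$ is finite-dimensional. Let $\Pi$ be the set of pairs that end up identified. It is enough to show that $\Pi$ is finite. Suppose not, and call an orbit of pairs \emph{frequent} if it meets $\Pi$ in an infinite set. All but finitely many elements of $\Pi$ lie in frequent orbits.

Let $K_1'\subseteq K_1$ be spanned by the differences of those pairs of $\Pi$ that lie in frequent orbits. Let $K_0'\subseteq K_0$ be spanned by the differences of their corresponding endpoints. The kernel of $K_0'/\partial K_1'\to H_0(K_*)$ embeds in $\partial K_1/\partial K_1'$, and $K_1'$ has finite codimension in $K_1$. Hence $K_0'/\partial K_1'$ is finite-dimensional.

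Now identify every pair in every frequent orbit, and fold. This gives a model $Y_1$ with fewer orbits of edges than $Y$. Let $\KK$ be the kernel of $Y\to Y_1$. The module $H_0(\KK)$ is generated by the classes of pairs in frequent orbits. Each of these is recurrent, because infinitely many elements of $Q$ move it into the image of $K_0'/\partial K_1'$. So $H_0(\KK)$ is thin. By \eqref{eq:les}, $H_1(Y_1)$ is thin, contrary to the choice of $Y$.
\end{proof}

A \emph{finite modification} of $Y$ is a map $Y\to Y'$ of connected near-immersions over $X$ that identifies only finitely many cells with others and misses only finitely many cells. It is not required to be equivariant.

\begin{lemma}\label{lem:modify}
Any finite set of loops in $Y$ becomes null-homotopic in some finite modification.
\end{lemma}

\begin{proof}
Choose a finite connected subcomplex $W\subseteq X$ in which the images of the loops are null-homotopic. Identify all pairs that lie over edges of $W$, and fold. By Lemma \ref{lem:finite} this is a finite modification. It has at most one edge over each edge of $W$, and hence at most one $2$-cell over each $2$-cell of $W$. Now glue on a copy of $W$, identifying each of these edges and $2$-cells with its image. The result is still a near-immersion, and the loops now lie in $W$.
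\end{proof}

The last ingredient is Howie's theorem that independent systems of equations over locally indicable groups are solvable \cite{How}. We use it in the following form. Let $Y\subseteq Y''$ be connected $2$-complexes, with finitely many cells outside $Y$. If $H_2(Y'',Y)=0$ and $\pi_1Y$ is locally indicable, then $\pi_1Y\to\pi_1Y''$ is injective.

\begin{lemma}\label{lem:core}
The model $Y$ is contractible.
\end{lemma}

\begin{proof}
We first show that $H_1(Y)=0$. Otherwise, since $H_1(Y)$ is thin, some cycle $z$ represents a non-zero recurrent class. By Lemma \ref{lem:modify}, $z$ bounds a chain $c$ in a finite modification $Y'$. Choose a finite subcomplex $W\subseteq X$ over which lie $z$, $c$, all the identified cells and all the new cells.

Since $z$ is recurrent and $Q$ acts freely on edges, we can choose $g_1,\dots,g_n\in Q$ such that the complexes $g_iW$ have no edges in common and the classes of the $g_iz$ are linearly dependent. Write $\sum\lambda_ig_iz=\partial b$, where $b\in C_2(Y)$ and not all $\lambda_i$ are zero.

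Perform the $n$ translated modifications simultaneously, obtaining $Y^*$. This is a near-immersion, because each edge of $X$ and the $2$-cells containing it are affected by at most one of them. By Lemma \ref{lem:collapse}, $H_2(Y^*)=0$, so $b$ maps to $\sum\lambda_ig_ic$. The $2$-cells not lying over any $g_iW$ are unchanged in $Y^*$, so they do not occur in $b$. Thus $b=\sum b_i$ with $b_i$ lying over $g_iW$. Since these complexes share no edges, $\partial b_i=\lambda_ig_iz$ for each $i$. As $z$ is not a boundary, every $\lambda_i$ is zero. This contradiction shows that $H_1(Y)=0$.

Now let $\gamma$ be a loop in $Y$, and let $Y\to Y'$ be a finite modification that kills it. Choose a finite subcomplex $V\subseteq Y$ containing all the identified cells and the preimages of the boundaries of the new cells. Let $V'\subseteq Y'$ consist of the image of $V$ and the new cells. Then $Y'=Y\cup_VV'$.

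By Lemma \ref{lem:collapse}, $V$ and $V'$ collapse to graphs $\Lambda$ and $\Lambda'$. So $Y'$ is homotopy equivalent, compatibly with the maps from $Y$, to the $2$-complex $Y''$ obtained by attaching to $Y$ the mapping cylinder of a map $\Lambda\to\Lambda'$. We have $H_2(Y'')=H_2(Y')=0$ and $H_1(Y)=0$, so $H_2(Y'',Y)=0$. The group $\pi_1Y$ is locally free, and Howie's theorem shows that it injects into $\pi_1Y''\cong\pi_1Y'$. Therefore $\gamma$ is null-homotopic in $Y$.

So $Y$ is a simply connected $2$-complex with $H_2(Y)=0$, and hence is contractible.
\end{proof}

\section{A spiral argument}\label{sec:spiral}

It remains to construct stackings. For left-orderable factors this was done by Chen and Lodha.

\begin{lemma}\label{lem:ordered}
In case (a) of Definition \ref{def:admissible}, $w$ has a stacking.
\end{lemma}

\begin{proof}
We may take $w=a_1b_1\cdots a_nb_n$ to be cyclically reduced. By \cite[Theorem F]{CL}, there is a right action of $G$ on $\RR$ by increasing homeomorphisms, and a point $x$ with $xw=x$, such that the points $xp$ are distinct as $p$ runs over the non-empty prefixes of $w$.

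Let $\ell$ be the axis of $w$, and give the line $g\ell$ the height $xg^{-1}$. Comparison of heights is $G$-invariant. The lines through the base edge are the $p^{-1}\ell$, and they have distinct heights. At a vertex, order the lines by height, breaking ties by independent uniform labels in $[0,1]$.
\end{proof}

In case (b) the factors may have no non-trivial action on the line. Instead we let the height of each line increase steadily along it, so that the loop $w$ lifts to a spiral.

\begin{lemma}\label{lem:spiral}
Let $w$ be neither a proper power nor conjugate into a factor. Suppose that $w$ lies in a subgroup $K\leq G$ such that $G/K$ has a $G$-invariant total order, and that there is a homomorphism $\varphi\colon K\to\ZZ$ with $\varphi(w)=1$. Then $w$ has a stacking.
\end{lemma}

\begin{proof}
Let $\ell$ be the axis of $w$, and choose a homeomorphism $\tau\colon\ell\to\RR$ with $\tau(wp)=\tau(p)+1$. The \emph{class} of the line $g\ell$ is the coset $gK$. Fix a representative $g$ of each class, and give the line $gk\ell$, for $k\in K$, the \emph{clock}
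\[
\tau_{gk\ell}(gkp)=\tau(p)+\varphi(k)\qquad(p\in\ell).
\]
This is well defined because $\varphi(w)=1$. Changing $g$ shifts all the clocks in its class by the same integer. So, for lines $\ell_1$ and $\ell_2$ in the same class, the function $\tau_{\ell_1}-\tau_{\ell_2}$ on $\ell_1\cap\ell_2$ is defined in a $G$-invariant way.

Suppose that the clocks of two distinct lines $\ell_i=gk_i\ell$ agree at a point $q=gk_1p_1=gk_2p_2$. Then $\tau(p_1)-\tau(p_2)$ is an integer. After multiplying $k_2$ on the right by a power of $w$, we may therefore assume that $p_1=p_2$. The element $h=gk_2k_1^{-1}g^{-1}$ then shows that
\begin{equation}\label{eq:tie}
\text{some $h\neq1$ fixes $q$ and carries the oriented line $\ell_1$ to $\ell_2$.}
\end{equation}
In particular $q$ is a vertex. If $q$ were interior to the segment $\ell_1\cap\ell_2$, then $h$ would permute the two edges of $\ell_1$ at $q$. Then $h^2$ would fix an edge and be trivial, which is impossible as $G$ is torsion-free.

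So $\tau_{\ell_1}-\tau_{\ell_2}$ has constant non-zero sign on the interior of $\ell_1\cap\ell_2$. Compare two lines that share an edge first by class, and then by this sign.

Now fix a vertex $v$. Preorder the lines through $v$ first by class, and then by the time that their clocks show at $v$. This preorder is $G_v$-invariant. By continuity, each of its strict inequalities agrees with the comparisons above.

Consider a maximal set of tied lines. By \eqref{eq:tie}, no two of them have the same incoming edge at $v$, or the same outgoing edge. So two of them share an edge only if the outgoing edge of one, say $\ell_1$, is the incoming edge of the other, say $\ell_2$. In that case $\ell_1$ is the higher, and we call $\ell_2$ the \emph{successor} of $\ell_1$. Each line has at most one successor and at most one predecessor.

Succession has no cycles. Indeed, by \eqref{eq:tie} the successor of $\ell_1$ is $a\ell_1$, where $a\in G_v$ is the unique element that takes the incoming edge of $\ell_1$ to its outgoing edge. The further successors, as long as they exist, are the lines $a^j\ell_1$. These are distinct, because $a$ has infinite order.

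The tied lines therefore fall into chains, each of them totally ordered by succession. Order the chains among themselves by independent uniform labels in $[0,1]$. Doing this for every tie gives a $G_v$-invariant random order that agrees with all our comparisons.
\end{proof}

Both theorems of the introduction now follow.

\begin{proof}[Proof of Theorems \ref{main} and \ref{wcycles}]
In case (a), $w$ has a stacking by Lemma \ref{lem:ordered}. In case (b), let $\pi\colon G\to F$ be the given homomorphism to a free group. Then $\langle\pi(w)\rangle$ is a maximal cyclic subgroup. By a theorem of Antol\'in, Dicks and \v{S}uni\'c \cite{ADS}, which extends one of Duncan and Howie, its cosets have an $F$-invariant total order. So Lemma \ref{lem:spiral} applies to $K=\pi^{-1}\langle\pi(w)\rangle$, and again $w$ has a stacking.

Theorem \ref{wcycles} is Lemma \ref{lem:count} with $N_0=1$ and $Q=S$. The system is $\CC$ on the vertices and edges of $T'$ and on the lines of $\mathcal L$, and zero elsewhere.

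For Theorem \ref{main}, the factors embed by Lemma \ref{lem:frei}. The model $Y$ of Lemma \ref{lem:core} is cocompact and contractible. Its stabilizers are contained in those of $X$, and so they have the stated form.
\end{proof}

\begin{thebibliography}{GMW26}

\bibitem[ADS18]{ADS} Y.~Antol\'in, W.~Dicks and Z.~\v{S}uni\'c, \emph{Left relatively convex subgroups}, in Topological methods in group theory, Cambridge Univ. Press, 2018.

\bibitem[Bau74]{Bau} G.~Baumslag, \emph{Some problems on one-relator groups}, in Proc. Second Internat. Conf. Theory of Groups, Lecture Notes in Math. 372, Springer, 1974.

\bibitem[CL25]{CL} L.~Chen and Y.~Lodha, \emph{The Wiegold problem and free products of left-orderable groups}, preprint, 2025.

\bibitem[CT00]{CT} J.~M. Corson and B.~Trace, \emph{Diagrammatically reducible complexes and Haken manifolds}, J. Austral. Math. Soc. Ser. A \textbf{69} (2000).

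\bibitem[DH91]{DH} A.~J. Duncan and J.~Howie, \emph{The genus problem for one-relator products of locally indicable groups}, Math. Z. \textbf{208} (1991), 225--237.

\bibitem[FR05]{FR} M.~Forester and C.~Rourke, \emph{Diagrams and the second homotopy group}, Comm. Anal. Geom. \textbf{13} (2005).

\bibitem[GMW26]{GMW} A.~Gonz\'alez, T.~Mittal and A.~Wood, \emph{One-relator products of left-orderable groups}, arXiv:2611.33084.

\bibitem[HW16]{HW} J.~Helfer and D.~T. Wise, \emph{Counting cycles in labeled graphs: the nonpositive immersion property for one-relator groups}, Int. Math. Res. Not. (2016), arXiv:1410.2579.

\bibitem[How81]{How} J.~Howie, \emph{On pairs of $2$-complexes and systems of equations over groups}, J. Reine Angew. Math. \textbf{324} (1981), 165--174.

\bibitem[HS23]{HS} J.~Howie and H.~Short, \emph{Coherence and one-relator products of locally indicable groups}, Groups Geom. Dyn. \textbf{17} (2023).

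\bibitem[JL25]{JL} A.~Jaikin-Zapirain and M.~Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. (2) \textbf{201} (2025).

\bibitem[JLS25]{JLS} A.~Jaikin-Zapirain, M.~Linton and P.~S\'anchez-Peralta, \emph{Group pairs, coherence and Atiyah conjecture}, preprint, 2025.

\bibitem[Kly93]{K93} A.~A. Klyachko, \emph{A funny property of sphere and equations over groups}, Comm. Algebra \textbf{21} (1993).

\bibitem[Kly06]{K06} A.~A. Klyachko, \emph{How to generalize known results on equations over groups}, Math. Notes \textbf{79} (2006).

\bibitem[Lin92]{Lin} P.~A. Linnell, \emph{Zero divisors and $L^2(G)$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{315} (1992).

\bibitem[LW17]{LW17} L.~Louder and H.~Wilton, \emph{Stackings and the $W$-cycles conjecture}, Canad. Math. Bull. \textbf{60} (2017).

\bibitem[LW20]{LW20} L.~Louder and H.~Wilton, \emph{One-relator groups with torsion are coherent}, Math. Res. Lett. \textbf{27} (2020).

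\bibitem[LW22]{LW22} L.~Louder and H.~Wilton, \emph{Negative immersions for one-relator groups}, Duke Math. J. \textbf{171} (2022).

\bibitem[L\"uc02]{Lu} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Min12]{Min} I.~Mineyev, \emph{Submultiplicativity and the Hanna Neumann conjecture}, Ann. of Math. (2) \textbf{175} (2012).

\bibitem[Sho25]{Sh} Y.~Shomroni, \emph{Probabilistic Hanna Neumann conjectures}, preprint, 2025.

\bibitem[Wis22]{Wise} D.~T. Wise, \emph{Coherence, local indicability and nonpositive immersions}, J. Inst. Math. Jussieu \textbf{21} (2022).

\end{thebibliography}

\end{document}
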